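\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ZZ}{\mathfrak Z}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\hG}{\widehat G}
\newcommand{\sN}{\mathsf N}
\newcommand{\sn}{\mathsf n}
\newcommand{\sX}{\mathsf X}
\newcommand{\bd}{\mathbf d}
\newcommand{\bs}{\backslash}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cusp}{\mathrm{cusp}}

\begin{document}

\title{Cusp forms on loop groups at the critical level}
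\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we develop the spectral theory of arithmetic quotients of loop groups at the critical level. For every simple simply connected Chevalley group we construct commuting Hecke operators indexed by the primes of $\Z((t))$, and we prove that the space of cusp forms has an orthonormal basis of joint eigenfunctions of these operators and of the center of the completed enveloping algebra. We prove a Weyl law for the cusp forms, which shows that there are infinitely many, and we obtain an explicit family of them from the periodic Toda lattice.
\end{abstract}

\maketitle

\section{Introduction}

Automorphic forms on loop groups go back to H. Garland, who established the reduction theory of their arithmetic subgroups \cite{G1} and constructed their Eisenstein series \cite{G2}. Much is now known about these series \cite{Li, GMP}, their relation to theta functions \cite{GZ, CZ}, and the Hecke algebras of $p$-adic loop groups \cite{BK2, BKP}.

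Far less is known about cusp forms. A. Braverman and D. Kazhdan asked in \cite[\S6.1]{BK3} whether a reasonable notion of them exists. D. Liu and Y. Zhu \cite{LZ} called a function cuspidal if its constant terms along the standard proper parabolic subgroups vanish, and used theta lifting to produce nonzero cuspidal functions on the loop group of $\mathrm{SL}_2$. They expected these functions to be Hecke eigenforms and to be finite under the center of the completed enveloping algebra. They left this open, and remarked that a spectral theory for loop groups seemed out of reach. As far as we know, no cuspidal eigenform on a loop group has been exhibited. The purpose of this paper is to provide a spectral theory, and to deduce that cuspidal eigenforms exist in abundance.

We first recall the finite dimensional picture. The cuspidal part of $L^2(G(\Z)\bs G(\R)/K)$ has an orthonormal basis of joint eigenfunctions of the center of the enveloping algebra and of the Hecke operators. That there are infinitely many of them, and that they obey Weyl's law, is due to A. Selberg for $\mathrm{SL}_2$; see \cite{Mu, LV} for higher rank. The proofs use Haar measure and convolution, which are not available on a loop group.

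In the loop setting there are two further parameters, the loop rotation $q>1$ and the level. The Casimir operator contains the term $2(c+h^\vee)\,t\frac{d}{dt}$, so that in general it is an evolution operator in $q$. The spherical Hecke operators of \cite{BK2} also change $q$. We shall fix $q$ and work at the \emph{critical level}, where this term disappears and the completed enveloping algebra has a large center $\ZZ$ \cite{FF}.

Let $G$ be any simple simply connected Chevalley group, let $\Gamma=G(\Z((t)))$, and let $X$ be the symmetric space of the centrally extended group $G(\R((t)))$ with rotation parameter $q$. Functions of critical level behave as half-densities on $\Gamma\bs X$, so they form a Hilbert space $L^2$ with a cuspidal subspace $L^2_\cusp$. The ring $\Z((t))$ is a principal ideal domain whose residue fields are local fields. For example the primes $p$ and $p-t$ give $\mathbb F_p((t))$ and $\Q_p$. To a prime $\varpi$ and a dominant coweight $\mu$ we attach the operator
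\begin{equation}\label{intro}
\T_sf(x)=\int_{s\sN(\Z((t)))s^{-1}\bs \sN(\Z((t)))}f(s^{-1}\sn x)\,d\sn,\qquad s=\varpi^\mu,
\end{equation}
where $\sN$ is a maximal unipotent subgroup of $G$. The domain of integration is neither discrete nor compact. We prove that at the critical level the integral converges and is again $\Gamma$-invariant, and that the $\T_s$ are commuting bounded normal operators (Theorem \ref{hecke}).

Our main result, Theorem \ref{main}, states that \emph{$L^2_\cusp$ has an orthonormal basis $f_1,f_2,\ldots$ of continuous functions which are eigenfunctions of the whole center $\ZZ$ and of all the Hecke operators}. The basis is infinite, and its Laplace eigenvalues satisfy
\begin{equation}\label{growth}
\lambda_j\ \asymp\ \sqrt{\log j}\;\exp\sqrt{\frac{8\log q\,\log j}{\dim G}}\qquad (j\to\infty).
\end{equation}
Each Hecke operator is nonzero on infinitely many $f_j$. We also show that every eigenfunction of the quantum periodic Toda lattice gives a cuspidal Hecke eigenform by a Poincar\'e series (Proposition \ref{toda}).

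The paper is organized as follows. In Section \ref{s2} we construct the inner product. In Section \ref{s3} we prove that the Laplacian has discrete spectrum and that $\ZZ$ acts on its eigenspaces. The main tool is finite propagation speed, used as in P. Chernoff's work \cite{C}. In Section \ref{s4} we prove the Weyl law, with cuspidal test functions modelled on the minimal $K$-types of A. Moy and G. Prasad \cite{MP}. Section \ref{s5} treats the Hecke operators. They are arithmetic analogs of the operators on half-densities for curves over local fields studied in \cite{BK1, Ko, EFK, BK4}, and Lemma \ref{symbol} is the counterpart of the description in \cite{BD} of the canonical bundle of an orbit in the affine Grassmannian. In Section \ref{s6} we prove the main theorem and give the Toda examples. These were suggested by the simple supercuspidal representations of \cite{GR} and by the relation between the Toda lattice and the critical level in \cite{E}.

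We add three comments on the scope of the results.
\begin{itemize}
\item We work over $\Q$, with everywhere unramified forms.
\item The operators \eqref{intro} differ from those of \cite{BK2}, and we do not decide whether the particular theta lifts of \cite{LZ} are eigenforms.
\item Each $f_j$ determines an oper for the dual group on the formal punctured disc (Remark \ref{oper}) and a system of Hecke eigenvalues. To say which of these data occur would be a Langlands correspondence for loop groups, and we do not address this.
\end{itemize}

\section{Arithmetic quotients of loop groups}\label{s2}

\subsection{The symmetric space}
Let $G$ be a simple simply connected Chevalley group over $\Z$ of rank $\ell$, with split maximal torus $T$ and Borel subgroup $T\sN$. Let $\g\supset\h$ be the real Lie algebras of $G$ and $T$, and $\g_\Z$ the Chevalley lattice. The invariant form $(\,,)$ is normalized so that long roots have square length $2$. We follow \cite{Kac} for the affine algebra $\hat\g=\g[t,t^{-1}]\oplus\R c$, extended by $\bd=t\frac d{dt}$. Its simple roots are $\alpha_0,\ldots,\alpha_\ell$, and $\delta=\sum m_i\alpha_i$ with all $m_i>0$. The Weyl vector $\rho$ has $\rho(c)=h^\vee$ and $\rho(\bd)=0$, and we write $\rho_0=\rho|_\h$.

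The tame symbol defines a central extension of $G(\R((t)))$ by $\R^\times$. Dividing by $\pm1$ we obtain
\[
1\longrightarrow Z\longrightarrow \hG\longrightarrow G(\R((t)))\longrightarrow 1,\qquad Z=\exp(\R c)=\R_{>0}.
\]
Put $R=\Z((t))$ and $R_+=\Z[[t]]$. Since $R$ is Euclidean, $\Gamma=G(R)$ is generated by its root subgroups $x_\alpha(R)$ \cite{S}. It is perfect, because $t$ and $t^2-1$ are units. The extension splits uniquely over $\Gamma$ and over $G(\R[[t]])$, and the two splittings agree on $G(R_+)$. We regard these groups as subgroups of $\hG$.

Let $U\subset G(\R[[t]])$ be the preimage of $\sN(\R)$, with Lie algebra $\mathfrak u$, and let $B=ZT(\R)U$. Let $N_n\subset U$, $n\ge1$, be the congruence subgroup of level $t^n$. For $0\le j\le \ell$ let $U_j\supset N_2$ be the unipotent radical of the $j$-th standard maximal parabolic subgroup; its roots are those with positive $\alpha_j$-coefficient. Let $S_i$ be the copy of $\mathrm{SL}_2(\R)$ attached to $\alpha_i$. The roots $\sum k_j\alpha_j$ with $\sum_{j\ne i}k_j\geq n$ define a subgroup $N_n^{(i)}$ normalized by $B$ and $S_i$, and these subgroups are cofinal with the $N_n$. For $U'\subset U$ we write $U'(\Z)=U'\cap\Gamma$.

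Fix $q>1$. We need the following facts from \cite{G1}; see also \cite[\S3]{Li}.

(G1) The group $\hG$ acts, up to sign, on the integrable module $V$ of highest weight $\rho$. This module has a contravariant inner product $\{\,,\}$ and a $\Gamma$-stable graded lattice $V_\Z$, whose extremal components are spanned by unit vectors. If $K$ is the stabilizer of $\{\,,\}$, then $\hG=UZ\exp(\h)K$ with uniqueness of expression.

(G2) Let $\hG_\Q$ be the preimage of $G(\Q((t)))$ and $B_\Q=B\cap\hG_\Q$. Then $\hG_\Q=\bigsqcup_wB_\Q wB_\Q=\Gamma B_\Q$, where $w$ runs over the affine Weyl group. The group $\Gamma$ is generated by $\Gamma\cap B=T(\Z)U(\Z)$ and the groups $S_i(\Z)$.

By (G1), every point of $X=\hG q^{\bd}/K$ is uniquely of the form $zua$ with $z\in Z$, $u\in U$ and
\[
a=\exp(H)q^{\bd},\qquad H\in\h,\qquad a^{\alpha+n\delta}=e^{\alpha(H)}q^n.
\]
Thus $Z\bs X=U\times\h$.

(G3) Every $\Gamma$-orbit in $Z\bs X$ contains a point with $a^{\alpha_i}\geq\sqrt3/2$ for all $i$.

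Since $a^\delta=q$, the inequalities in (G3) define a compact simplex in $\h$. It contains the nonempty open alcove $\mathcal C=\{H: a^{\alpha_i}>1\text{ for all }i\}$. The quotient $[U]=U(\Z)\bs U$ is an inverse limit of compact nilmanifolds, and we denote by $du$ its invariant probability measure.

A function $f$ on $X$ has \emph{level} $l$ if $f(zx)=z^lf(x)$. It is \emph{critical} if $l=h^\vee$, and we then put $f^\flat(u,H)=a^{-\rho}f(ua)$. A function is \emph{cylindrical} if it comes from a smooth function on one of the finite dimensional manifolds $N_n\bs X$. Let $e_\beta$ run over a basis of root vectors of $\mathfrak u$ whose adjoints $e_{-\beta}$ on $V$ form the dual basis.

\begin{lemma}\label{action}
The group $\hG$ acts on cylindrical functions by left translation, and the derivatives of the real root subgroups generate an action of $\hat\g$ by derivations. At $x_0=q^{\bd}K$ one has $(e_{-\beta}f)(x_0)=q^{2\beta(\bd)}(e_\beta f)(x_0)$.
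\end{lemma}

\begin{proof}
Consider the cylindrical functions $\mathsf g_{v,v'}(x)=\{x^{-1}v,x^{-1}v'\}$ for $v,v'\in V$. On a finite dimensional $B$-stable subspace of $V$, the triangular matrix of $(zua)^{-1}$ is a smooth function of its Gram matrix. If the subspace is large, this matrix determines $x$ modulo $N_n$. Hence the cylindrical functions are exactly the smooth functions of finitely many $\mathsf g_{v,v'}$, and the first assertion follows.

For $Y\in\hat\g$ put $Y\mathsf g_{v,v'}=\mathsf g_{Yv,v'}+\mathsf g_{v,Yv'}$ and extend by the chain rule. This is well defined for a real root vector, being a derivative of the group action. It is then well defined for commutators of such vectors, which span $\hat\g$. The last assertion holds because $e_\beta-e_{-\beta}$ is skew on $V$.
\end{proof}

\subsection{Poincar\'e series and the inner product}

\begin{lemma}\label{siegel}
Let $\Omega\subset U$ and $C\subset\h$ be compact. There are only finitely many cosets $U(\Z)\gamma\subset\Gamma$ such that $\gamma(\Omega\times C)$ meets $U\times C$. If $\gamma(U\times\mathcal C)$ meets $U\times\mathcal C$, then $\gamma\in T(\Z)U(\Z)$.
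\end{lemma}

\begin{proof}
Let $x=ua$ and $\gamma x=u'a'$, where we absorb the central factor into $a'$. Let $v\in V_\Z$ be a highest weight vector of length one, and suppose $\gamma^{-1}\in B_\Q wB_\Q$. The vector $\gamma^{-1}v\in V_\Z$ involves only weights $\geq w\rho$, and its component of weight $w\rho$ is nonzero. Hence $a'^{-\rho}=\|x^{-1}\gamma^{-1}v\|\geq a^{-w\rho}$. By symmetry $a^{-\rho}\geq a'^{-w^{-1}\rho}$, so that
\[
a^{\rho-w\rho}\,a'^{\rho-w^{-1}\rho}\leq1.
\]
Each exponent is a sum of distinct positive roots, as many as the length of $w$. On $\mathcal C$ this forces $w=1$. On $C$ we have $a^\beta\to\infty$ uniformly as $\beta$ runs over the positive roots, so only finitely many $w$ occur. For each of them $a'^{-\rho}\le a^{-\rho}a'^{w^{-1}\rho-\rho}$ is bounded. Thus $\gamma^{-1}v$ lies in a bounded subset of a lattice of finite rank, and this vector determines the coset $(\Gamma\cap B)\gamma$.
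\end{proof}

For a $U(\Z)$-invariant function $\phi$ put $\PP\phi(x)=\sum_{\gamma\in U(\Z)\bs\Gamma}\phi(\gamma x)$. If $H$ is bounded on the support of $\phi$, the sum is locally finite by Lemma \ref{siegel}. For a $U(\Z)$-invariant function $F$ of level $2h^\vee$ put
\[
I(F)=\int_{[U]\times\h}F(ua)\,a^{-2\rho}\,du\,dH.
\]

\begin{lemma}\label{measure}
(i) The integral of functions of level $2h^\vee$ over $ZN^{(i)}_n\bs X$ against $a^{-2\rho}du\,dH$ is invariant under $S_i$.

(ii) If $F,F'\geq0$ are $U(\Z)$-invariant of levels $2h^\vee$ and $0$, then $I(F\cdot\PP F')=I(\PP F\cdot F')$.
\end{lemma}

\begin{proof}
The space $N_n^{(i)}\bs X$ is the product of $N_n^{(i)}\bs N_1^{(i)}$, the upper half plane of $S_i$, and the set of torus components on which $\alpha_i$ is trivial. The group $S_i$ acts unimodularly on the first factor and trivially on the third. Since $\rho(\alpha_i^\vee)=1$, the measure on the second factor is the hyperbolic one. This proves (i).

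For (ii), lift the measure to the coverings $\Sigma\bs U$ of $[U]$, where $\Sigma\subset U(\Z)$ contains some $N_n(\Z)$. Decompose both sides according to the double cosets $U(\Z)\gamma U(\Z)$. It then suffices to show that $\gamma$ carries the integral over $Z\Sigma\bs X$ to the integral over $Z\gamma\Sigma\gamma^{-1}\bs X$, whenever both groups lie in $U(\Z)$. This property is local, hence independent of $\Sigma$ and stable under products of elements $\gamma$. It is clear for $\gamma\in\Gamma\cap B$. For $\gamma\in S_i(\Z)$ take $\Sigma=N^{(i)}_n(\Z)$. Then $\gamma$ preserves the probability measures on the fibers $\Sigma\bs N_n^{(i)}$, and (i) applies to the base. We conclude by (G2).
\end{proof}

Let $\chi_0(H)\geq0$ be smooth, compactly supported, and positive on the simplex of (G3). Then $\chi=\chi_0\cdot\PP(\chi_0^2)^{-1/2}$ is cylindrical and $\PP(\chi^2)=1$. For $\Gamma$-invariant $F$ of level $2h^\vee$ we define $\int_{\Gamma\bs X}F=I(\chi^2F)$. Lemma \ref{measure} shows that this does not depend on $\chi$, and that $\int_{\Gamma\bs X}\PP F=I(F)$.

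Let $L^2$ be the Hilbert space of $\Gamma$-invariant critical functions with $\langle f,f'\rangle=\int_{\Gamma\bs X}f\bar f'$. Let $\D_c$ be the space of $U(\Z)$-invariant critical cylindrical functions on whose support $H$ is bounded. Then
\begin{equation}\label{unfold}
\langle\PP\phi,f\rangle=I(\phi\bar f),\qquad \phi\in\D_c,\ f\in L^2.
\end{equation}
For compact $C\subset\h$ the function $\PP(1_{U\times C})$ is bounded. Hence
\begin{equation}\label{local}
\int_{[U]\times C}|f^\flat|^2\ll_C\|f\|^2,
\end{equation}
and $\PP$ is bounded on square integrable functions supported in $U\times C$. Since $f=\PP(\chi^2f)$, the space $\D=\PP\D_c$ is dense in $L^2$. It consists of the $\Gamma$-invariant critical functions which agree with a cylindrical function on each $U\times C$.

As in \cite{LZ}, we call $f$ \emph{cuspidal} if
\[
f_{U_j}(x):=\int_{U_j(\Z)\bs U_j}f(ux)\,du=0,\qquad 0\le j\le\ell.
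\]
By \eqref{unfold}, the cuspidal subspace $L^2_\cusp$ is the orthogonal complement of the functions $\PP\phi$, where $\phi\in\D_c$ is invariant under some $U_j$.

\subsection{Coordinates}
Let $Y_1,Y_2,\ldots$ be the Chevalley basis of $\mathfrak u$, ordered by the degree $n_j$ in $t$ and then by height. There are $\dim G$ vectors of each positive degree. This is a Malcev basis adapted to $U(\Z)$. Thus for every $u_0\in U$ the map
\begin{equation}\label{cube}
(\sigma_j)\mapsto u_0\exp(\sigma_1Y_1)\exp(\sigma_2Y_2)\cdots
\end{equation}
identifies $[0,1)^{\mathbb N}$ with a fundamental domain for $U(\Z)$, and Lebesgue measure with $du$. We use the coordinates with $u_0=1$. The average $E_n$ over $N_n(\Z)\bs N_n$ is then integration in the $\sigma_j$ with $n_j\geq n$.

We view elements of $\mathfrak u$ as left invariant vector fields on $U$. Let $\sX_1,\sX_2,\ldots$ be the following fields on $U\times\h$: the derivatives $\partial_i$ along an orthonormal basis of $\h$, and the fields $\sqrt2\,a^\beta e_\beta$. They are skew-symmetric for $du\,dH$, and they form a basis of the left invariant fields on the group $U\exp\h$, with bounded structure constants. Put $|\nabla\phi|^2=\sum_j|\sX_j\phi|^2$.

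\begin{lemma}\label{flat}
For $H$ in a compact set and $\sigma\in[0,1]^{\mathbb N}$, we have uniformly in the cylindrical function $\phi$
\[
|\nabla\phi|^2\asymp\sum_i|\partial_i\phi|^2+\sum_jq^{2n_j}|\partial\phi/\partial\sigma_j|^2 .
\]
\end{lemma}

\begin{proof}
Give $\mathfrak u$ the Hilbert norm for which the $e_\beta$ are orthonormal. The vectors $y_j=q^{n_j}\Ad(a)^{-1}Y_j$ form a Riesz basis with uniform constants. Let $u_{>j}$ be the product of the factors in \eqref{cube} after the $j$-th. Then
\[
q^{n_j}\partial/\partial\sigma_j=\Ad(a)My_j,\qquad\text{where}\quad My_j=\Ad(a^{-1}u_{>j}a)^{-1}y_j.
\]
The operators $\operatorname{ad}Y_i$ on $\mathfrak u$ are uniformly bounded, so $\|My_j-y_j\|\ll q^{-n_j}$. Thus $M-1$ is bounded and strictly triangular, and it has norm at most $1/2$ on the span of the $y_j$, $j>J$, for a fixed $J$. It follows that $M$ and $M^{-1}$ are uniformly bounded.
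\end{proof}

\section{The center and the discrete spectrum}\label{s3}

\subsection{Invariant differential operators}
On critical functions $c$ acts by $-h^\vee$, and a cylindrical function is killed by $t^n\g[t]$ for large $n$. Hence the center $\ZZ$ of the completed enveloping algebra of $\hat\g_{\mathbb C}$ at the critical level acts on critical cylindrical functions. We define the Laplacian by
\begin{equation}\label{lap}
(\Delta f)^\flat=-\sum_j\sX_j^2f^\flat .
\end{equation}
The sum is finite on each cylindrical function.

\begin{lemma}\label{center}
Each $D\in\ZZ$ acts by a differential operator on every $N_n\bs X$ and commutes with $\hG$. Its formal adjoint $D^*$ has the same properties and commutes with $\ZZ$. The operator $\Delta$ is given by an element of $\ZZ$.
\end{lemma}

\begin{proof}
Let $N$ be $N_n$ or $N_n^{(i)}$. Since $D$ commutes with the Lie algebra of $N$, it preserves $N$-invariance. On $N$-invariant functions it acts by an element of the ordinary enveloping algebra, hence by a differential operator. This operator commutes with the Lie algebras of the connected Lie groups $U\exp(\h)/N$ and, for $N=N^{(i)}_n$, $S_i$. So it commutes with these groups, which generate $\hG$.

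In particular $D$ acts on $f^\flat$ by a polynomial in the $\sX_j$, compatibly for varying $N$. Reversing the monomials, replacing $\sX_j$ by $-\sX_j$ and conjugating the coefficients defines $D^*$. By Lemma \ref{measure}(i), $D^*$ commutes with every $S_i$. So it commutes with $\hG$, with $\hat\g$, and with $\ZZ$.

At the critical level the Casimir element of \cite[\S2.5]{Kac} is $\sum H_i^2+2H_{\rho_0}+2\sum e_{-\beta}e_\beta$, where $\{H_i\}$ is an orthonormal basis of $\h$ and $H_{\rho_0}$ is dual to $\rho_0$. It lies in $\ZZ$. By Lemma \ref{action} it agrees with $-\Delta-(\rho_0,\rho_0)$ at $x_0$, hence everywhere by left invariance.
\end{proof}

These operators are local, so they act on $\D_c$ and $\D$ and commute with $\PP$. By \eqref{unfold} we have $\langle Df,f'\rangle=\langle f,D^*f'\rangle$ on $\D$. Integration by parts gives
\begin{equation}\label{ims}
\langle\Delta f,f\rangle=\int_{[U]\times\h}|\nabla(\chi f^\flat)|^2-|\nabla\chi|^2|f^\flat|^2,\qquad f\in\D.
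\end{equation}
By \eqref{local} there is a constant $C_0$ such that $\Delta+C_0\geq1$ on $\D$.

\subsection{The wave equation}
Let $\phi\in\D_c$ be $N_n$-invariant. On $N_n\bs U\times\h$ the operator \eqref{lap} is elliptic. Its symbol defines a complete metric for which $H$ is $1$-Lipschitz. By finite propagation speed (see \cite{C}), the problem
\[
(\partial_r^2+\Delta+C_0)\phi_r=0,\qquad \phi_0=\phi,\qquad \partial_r\phi_r|_{r=0}=0
\]
has a unique smooth solution, and $\phi_r\in\D_c$ for all $r\in\R$. By uniqueness, $\phi\mapsto\phi_r$ commutes with $\ZZ$ and preserves invariance under each $U_j$.

\begin{proposition}\label{wave}
The operator $\Delta$ is essentially self-adjoint on $\D$. The operators $W_r=\cos(r\sqrt{\Delta+C_0})$ satisfy $W_r\PP\phi=\PP\phi_r$, and they preserve $L^2_\cusp$.
\end{proposition}

\begin{proof}
Take any self-adjoint extension of $\Delta$ which is bounded below. The curve $r\mapsto\PP\phi_r$ is twice differentiable in $L^2$, lies in $\D$, and solves the wave equation. By the spectral theorem it equals $W_r\PP\phi$. Since $\D$ is dense, all such extensions have the same $W_r$ and therefore coincide. A semibounded operator with only one semibounded self-adjoint extension is essentially self-adjoint. Finally, the self-adjoint operator $W_r$ preserves the span of the $\PP\phi$ with $\phi$ invariant under some $U_j$, hence also its orthogonal complement.
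\end{proof}

We write $\Delta$ also for the closure. By the proposition, its spectral projections preserve $L^2_\cusp$. For large $\Lambda$ put
\[
L=\tfrac12\log(\Lambda/\log\Lambda).
\]

\begin{proposition}\label{upper}
The spectrum of $\Delta$ is discrete. The number $\mathcal N(\Lambda)$ of eigenvalues $\le\Lambda$, counted with multiplicity, satisfies
\[
\log\mathcal N(\Lambda)\le\frac{\dim G}{2\log q}L^2+O(L).
\]
\end{proposition}

\begin{proof}
By the min-max principle it suffices to bound the dimension of a finite dimensional subspace of $\D$ on which $\langle\Delta f,f\rangle\le(\Lambda+1)\|f\|^2$. Let $C\subset\h$ be a cube containing the support of $\chi_0$. The map $f\mapsto\chi f^\flat$ is an isometry into $L^2([0,1]^{\mathbb N}\times C)$. By \eqref{ims} and \eqref{local}, the flat energy of Lemma \ref{flat} is $O(\Lambda)\|f\|^2$ on the image of our subspace.

We compare with the Neumann eigenfunctions of the cube, counting the coordinates on $C$ as having degree $n_j=0$. The dimension is at most the number of sequences of integers $k_j\geq0$ with $\sum q^{2n_j}k_j^2\le C_1\Lambda$, for a constant $C_1$. With $\epsilon=e^{-2L}$ this number is at most
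\[
e^{\epsilon C_1\Lambda}\prod_j\sum_{k\geq0}e^{-\epsilon q^{2n_j}k^2}\ \le\ \Lambda^{C_1}\prod_j\left(1+e^Lq^{-n_j}\right).
\]
The logarithm of the right side is $\dim G\sum_{1\le n\le L/\log q}(L-n\log q)+O(L)$, which is the stated bound.
\end{proof}

\subsection{The eigenspaces}
Let $\mathcal V_\lambda$ be an eigenspace of $\Delta$ and $\Pi_\lambda$ the projection onto it. For $f\in\mathcal V_\lambda$, \eqref{unfold} shows that $E_nf$ is a weak solution of $\Delta E_nf=\lambda E_nf$ on a finite dimensional manifold. It is therefore smooth.

\begin{proposition}\label{zaction}
The algebra $\ZZ$ acts on $\mathcal V_\lambda$ by commuting normal operators, characterized by $E_n(Df)=D(E_nf)$ for all $n$. The action preserves $\mathcal V_\lambda\cap L^2_\cusp$, and $\Pi_\lambda D=D\Pi_\lambda$ on $\D$.
\end{proposition}

\begin{proof}
Let $D$ be an element of $\ZZ$ or the adjoint of one. It commutes with $W_r$ on $\D$, so for $f,f'\in\D$ we have $\langle W_rDf,f'\rangle=\langle W_rf,D^*f'\rangle$. Both sides are absolutely convergent cosine series in $r$. Comparing coefficients gives
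\begin{equation}\label{coef}
\langle\Pi_\lambda Df,f'\rangle=\langle\Pi_\lambda f,D^*f'\rangle .
\end{equation}
In particular $\Pi_\lambda f=0$ implies $\Pi_\lambda Df=0$. Since $\mathcal V_\lambda$ is finite dimensional and $\D$ is dense, $\Pi_\lambda\D=\mathcal V_\lambda$. So $D$ descends to $\mathcal V_\lambda$, and by \eqref{coef} its adjoint there is induced by $D^*$. Lemma \ref{center} gives commutativity and normality. The remaining assertions follow from \eqref{coef} with $f'=\PP\phi$, where $\phi$ is invariant under $N_n$ or $U_j$.
\end{proof}

\begin{proposition}\label{cont}
Every $f\in\mathcal V_\lambda$ is continuous. More precisely, the functions $(E_nf)^\flat$ and all their derivatives along the $\sX_j$ converge uniformly for bounded $H$.
\end{proposition}

\begin{proof}
Put $g_n=(E_{n+1}f-E_nf)^\flat$, and write $\Delta$ also for $-\sum\sX_j^2$, so that $\Delta g_n=\lambda g_n$. Fix a large ball in $\h$. The constants below may depend on the ball and on $f$, but not on $n$. For a real cutoff function $\eta(H)$ we have
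\begin{equation}\label{cacc}
\int|\nabla(\eta g)|^2=\operatorname{Re}\int\eta^2\bar g\,\Delta g+\int|\nabla\eta|^2|g|^2.
\end{equation}
Since $E_ng_n=0$, Lemma \ref{flat} and the Poincar\'e inequality on a cube give $\int|\nabla(\eta g_n)|^2\gg q^{2n}\int|\eta g_n|^2$. Following Agmon \cite{A}, take $\eta=\exp(\epsilon q^n\eta_0)-1$, where $\eta_0$ is a fixed cutoff equal to $1$ on the ball. Then $|\nabla\eta|^2\ll\epsilon^2q^{2n}(\eta^2+1)$. For small $\epsilon$ and large $n$, \eqref{cacc} and \eqref{local} give $\int|\eta g_n|^2\ll1$. Hence the $L^2$-norm $M_0$ of $g_n$ over the ball is $O(e^{-\epsilon q^n})$.

For $0\le r\le r_0$ let $M_r$ be the largest $L^2$-norm of a derivative $g=\sX_{j_1}\cdots\sX_{j_r}g_n$, over the ball with radius decreased by $r/r_0$. Only $O(n)$ of the fields act nontrivially, so $\Delta g-\lambda g$ is a sum of $O(rn)$ derivatives of order $r+1$ with bounded coefficients. Apply \eqref{cacc} with $|\nabla\eta|\ll r_0$, and in each of these terms move the outermost field onto $\eta^2\bar g$. For $Q^2=\int|\nabla(\eta g)|^2$ we get
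\[
Q^2\ll r_0^2M_r^2+r_0nM_r(Q+r_0M_r).
\]
Thus $M_{r+1}\ll r_0nM_r$. For $r_0=O(n)$ this gives $M_r\le e^{O(n\log n)}M_0$.

Finally, apply the inequality $|g(0)|\le\int_0^1(|g|+|g'|)$ successively along the $\partial_i$ and along the $Y_j$ with $n_j\le n$. Since \eqref{cube} is a fundamental domain for every $u_0$, the supremum of any fixed derivative of $g_n$ over a smaller ball is at most $e^{O(n)}\max_rM_r$, with $r_0=O(n)$. This is $O(e^{-\epsilon q^n/2})$, which is summable.
\end{proof}

\section{Existence of cusp forms and the Weyl law}\label{s4}

\subsection{Cuspidal Poincar\'e series}

\begin{lemma}\label{cuspidal}
Let $N$ be $U$ or one of the $N_m$, and let $\phi\in\D_c$. Suppose that on each $N$-orbit $\phi$ transforms by a character of $N(\Z)\bs N$ which is nontrivial on $N\cap bwU_jw^{-1}b^{-1}$ for all $b\in B_\Q$, all $w$ and all $j$. Then $\PP\phi$ is cuspidal.
\end{lemma}

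\begin{proof}
The constant term $(\PP\phi)_{U_j}(x)$ is a finite sum, over $\gamma\in U(\Z)\bs\Gamma/U_j(\Z)$, of the integrals of $\phi(\gamma ux)$ over $(U_j(\Z)\cap\gamma^{-1}U\gamma)\bs U_j$. By (G2), $N\cap\gamma U_j\gamma^{-1}$ is one of the groups in the statement. It is defined over $\Q$ and normal in $U\cap\gamma U_j\gamma^{-1}$. Integrating first over its compact arithmetic quotient gives zero.
\end{proof}

Let $m\geq1$ and identify $N_m/N_{m+1}$ with $\g$. An element $\xi\in\operatorname{Hom}(\g_\Z,\Z)$ defines a character $\psi_\xi=e^{2\pi i\xi}$ of $N_m(\Z)\bs N_m$. Suppose that $\xi$ corresponds, under $(\,,)$, to an element of $\g$ which is not nilpotent. Then $\xi$ vanishes on no Borel subalgebra.

Such a character satisfies the condition of Lemma \ref{cuspidal}. Indeed $w^{-1}\delta=\delta$ has positive $\alpha_j$-coefficient. So the image of $N_m\cap wU_jw^{-1}$ in $\g$ contains $\h$ and every root space $\g_\alpha$ for which the $\alpha_j$-coefficient of $w^{-1}\alpha$ is nonnegative. This image contains a Borel subalgebra, and so do its conjugates.

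Let $\Omega_m$ be the set of products $\prod_{n_j<m}\exp(\sigma_jY_j)$ with $0<\sigma_j<1/2$. For $\varphi\in C_c^\infty(\Omega_m\times\mathcal C)$ define $\phi=\phi_{\xi,\varphi}\in\D_c$ by
\[
\phi^\flat(\gamma u'u,H)=\psi_\xi(u')\varphi(u,H),\qquad \gamma\in U(\Z),\ u'\in N_m,\ u\in\Omega_m,
\]
and by zero elsewhere. On each $N_m$-orbit it transforms by a conjugate of $\psi_\xi$, so $\PP\phi$ is cuspidal.

Let $\kappa$ be the order of the center of $G(\Z)$, which acts trivially on $X$. A noncentral element of $T(\Z)$ changes the sign of a simple root coordinate, so it moves $U(\Z)N_m\Omega_m$ off itself. By Lemma \ref{siegel} we have $\PP\phi=\kappa\phi$ on $U(\Z)N_m\Omega_m\times\mathcal C$, and $\PP\phi$ vanishes outside the $\Gamma$-translates of this set. Hence
\begin{equation}\label{norms}
\|\PP\phi\|^2=\kappa\int|\varphi|^2,\qquad \langle\Delta\PP\phi,\PP\phi\rangle=\kappa\int|\nabla\phi^\flat|^2.
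\end{equation}

\subsection{The Weyl law}
Let $\mathcal N_\cusp(\Lambda)$ be the counting function of $\Delta$ on $L^2_\cusp$.

\begin{theorem}\label{weyl}
As $\Lambda\to\infty$, both $\log\mathcal N_\cusp(\Lambda)$ and $\log\mathcal N(\Lambda)$ are equal to
\[
\frac{\dim G}{8\log q}\,\log^2\Big(\frac{\Lambda}{\log\Lambda}\Big)+O(\log\Lambda).
\]
\end{theorem}

\begin{proof}
By Proposition \ref{upper} we only need a lower bound for $\mathcal N_\cusp$. Fix a non-nilpotent $\xi$ and a nonzero $\varphi_0\in C_c^\infty(\mathcal C)$. Put $m=\lfloor L/\log q\rfloor$, and $k_j=\lfloor e^Lq^{-n_j}\rfloor$ for $n_j<m$. Using disjoint translates of a rescaled bump function, choose a $k_j$-dimensional subspace of $C_c^\infty(0,1/2)$ on which $\|v'\|\ll k_j\|v\|$. Let $\varphi$ range over $\varphi_0$ times the tensor product of these subspaces.

In the coordinates \eqref{cube} we have
\[
\phi^\flat=\varphi\cdot\exp\Big(2\pi i\,\xi\Big(\Ad(u(0))\sum_{n_j=m}\sigma_jt^{-m}Y_j\Big)\Big).
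\]
The phase depends only on the coordinates of degrees $0$ and $m$, with bounded derivatives. By Lemma \ref{flat} and \eqref{norms},
\[
\frac{\langle\Delta\PP\phi,\PP\phi\rangle}{\|\PP\phi\|^2}\ll q^{2m}+\sum_{n_j<m}q^{2n_j}k_j^2\ll Le^{2L}\ll\Lambda .
\]
The functions $\PP\phi$ form a subspace of $\D\cap L^2_\cusp$ of dimension $\prod k_j$, and
\[
\sum\log k_j=\frac{\dim G}{2\log q}L^2+O(L).
\]
The min-max principle on $L^2_\cusp$ finishes the proof, because multiplying $\Lambda$ by a constant changes $L$ by $O(1)$.
\end{proof}

\section{Hecke operators}\label{s5}

\subsection{Definition}
By a \emph{prime} we mean a prime element $\varpi$ of $R$, multiplied by a unit so that $\varpi\in R_+$ and $\varpi(0)>1$. Each $R/\varpi^MR$ is a locally compact local ring, in which the images of the $t^nR_+$ form a basis of compact open neighborhoods of zero. In particular $k=R/\varpi R$ is a local field, and $|t|_k=\varpi(0)^{-1}$.

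For a coweight $\nu$ of the adjoint group put $\varpi^\nu=\exp(\nu\log\varpi)\in T(\R[[t]])$. It conjugates $x_\alpha(r)$ to $x_\alpha(\varpi^{\alpha(\nu)}r)$, so it normalizes $\hG_\Q$. Let $\mathcal S$ be the commutative monoid generated by the $\varpi^\mu$, with $\varpi$ prime and $\mu$ dominant.

For $s\in\mathcal S$ let $\sN_s=s\sN(R)s^{-1}\subset\sN(R)$. The quotient $\sN_s\bs\sN(R)$ is locally compact, with coordinates in $\prod_{\alpha>0}R/s^\alpha R$. We give it the invariant measure for which the image of $\sN(R_+)$ has volume one. For a $\Gamma$-invariant critical function $f$ put
\[
\T_sf(x)=\int_{\sN_s\bs\sN(R)}f(s^{-1}\sn x)\,d\sn .
\]

\begin{theorem}\label{hecke}
The integral converges absolutely for $f\in\D$. The operator $\T_s$ preserves $\D$ and commutes with $\ZZ$. It extends to a bounded operator on $L^2$ which preserves $L^2_\cusp$. One has $\T_s\T_{s'}=\T_{ss'}$, and the adjoint of $\T_{\varpi^\mu}$ is a positive multiple of $\T_{\varpi^{-w_0\mu}}$, where $w_0$ is the longest element of the finite Weyl group.
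\end{theorem}

For nonnegative functions, the identity $\T_s\T_{s'}=\T_{ss'}$ is Fubini's theorem for the chain $\sN_{ss'}\subset\sN_s\subset\sN(R)$. So it suffices to prove the other assertions for $s=\varpi^\mu$, with $\varpi$ fixed. We treat invariance, convergence and adjoints in turn.

\subsection{Invariance}
For a coweight $\nu$ let $\mathsf P_\nu\subset G$ be the parabolic subgroup with roots $\alpha(\nu)\le0$, and let $\nu^*$ be its character with differential $(\nu,\cdot)$ on $\h$. Recall the identity
\begin{equation}\label{dualcox}
\sum_{\alpha>0}\alpha(\nu)\,\alpha=h^\vee\nu^*.
\end{equation}

\begin{lemma}\label{symbol}
Let $s=\varpi^\nu$ and $\gamma\in\Gamma_s:=\Gamma\cap s\Gamma Zs^{-1}$. Then the reduction $\bar\gamma$ lies in $\mathsf P_\nu(k)$, and $s^{-1}\gamma s\in z\Gamma$ with $z=|\nu^*(\bar\gamma)|_k^{-1}$.
\end{lemma}

\begin{proof}
Let $\mathcal L=\g[[t]]$, and let the loop group act by the adjoint representation. Consider its extension by $\R_{>0}$ whose fiber over $g$ consists of the ratios of a Haar measure on $g\mathcal L/t^n\mathcal L$ to one on $\mathcal L/t^n\mathcal L$, for large $n$. By the comparison of the determinant and tame symbol extensions \cite[\S3]{Li}, it is the pushout of $\hG$ along $z\mapsto z^{\pm2h^\vee}$.

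Put $\mathfrak l_1=\g_\Z[[t]]$ and $\mathfrak l_2=\varpi^Ms\mathfrak l_1$, with $M$ so large that $\mathfrak l_2\subset\mathfrak l_1$. Both satisfy $\mathfrak l_i=\mathfrak l_i[t^{-1}]\cap\mathcal L$. Giving covolume one to the lattices $g\mathfrak l_i/t^n\mathfrak l_i$ and $\mathfrak l_i/t^n\mathfrak l_i$ splits the extension over $G(R)$ for $i=1$, and over $sG(R)s^{-1}$ for $i=2$. As these groups are perfect, the splittings are those induced by $\Gamma$ and $s\Gamma s^{-1}$. At $\gamma$ they differ by
\[
\frac{[\gamma\mathfrak l_1:\gamma\mathfrak l_2+t^n\mathfrak l_1]}{[\mathfrak l_1:\mathfrak l_2+t^n\mathfrak l_1]},
\]
which is the modulus of $\gamma$ on the locally compact group $\mathfrak l_1[t^{-1}]/\mathfrak l_2[t^{-1}]$.

Filter this group by powers of $\varpi$. The $j$-th graded piece is the quotient of $\g_\Z\otimes k$ by the sum of the weight spaces with $\alpha(\nu)\le j-M$. Hence $\bar\gamma$ preserves these subspaces and lies in $\mathsf P_\nu(k)$. The weight $\alpha$ occurs in $M+\alpha(\nu)$ graded pieces, so by \eqref{dualcox} the modulus is $|\nu^*(\bar\gamma)|_k^{2h^\vee}$.

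Thus $z=|\nu^*(\bar\gamma)|_k^{\pm1}$, with a sign independent of $\gamma$. To find the sign, take $\gamma=\lambda(t)$ for a coroot $\lambda$. Then $\Ad(\gamma)^{-1}H=H-(\lambda,H)c$ for $H\in\h$, so $z=\varpi(0)^{(\nu,\lambda)}=|\nu^*(\bar\gamma)|_k^{-1}$.
\end{proof}

From now on $s=\varpi^\mu$ with $\mu$ dominant.

\begin{lemma}\label{inv}
Let $f\geq0$ be $\Gamma$-invariant and critical. Then $\T_sf(x)$ is the $\Gamma$-invariant integral over $\Gamma_s\bs\Gamma$ of the density $\gamma\mapsto f(s^{-1}\gamma x)$. In particular $\T_sf$ is $\Gamma$-invariant.
\end{lemma}

\begin{proof}
For large $M$, the group $\Gamma_s$ contains the kernel of the surjection $\Gamma\to\mathcal G=G(R/\varpi^MR)$. The group $\mathcal G$ is locally compact, and it is unimodular because it is perfect. By Lemma \ref{symbol}, $F(\gamma)=f(s^{-1}\gamma x)$ descends to $\mathcal G$ and transforms on the left by $|\mu^*|_k^{-h^\vee}$ under the image $\mathcal G_s$ of $\Gamma_s$.

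By the Gauss decomposition over a local ring, $\mathcal G_s$ is generated by the torus and the elements $x_\alpha(\varpi^{\max(0,\alpha(\mu))}r)$. Moreover $\sN_s\bs\sN(R)$ is the open subset of $\mathcal G_s\bs\mathcal G$ lying over the big cell of $\mathsf P_\mu(k)\bs G(k)$, and its complement has measure zero.

The modular character of $\mathcal G_s$ is trivial on the root subgroups, which are unions of compact groups. By \eqref{dualcox}, conjugation by an element $h$ of the torus multiplies $d\sn$ by $|\mu^*(h)|_k^{h^\vee}$. So the functions which have an invariant integral over $\mathcal G_s\bs\mathcal G$ are exactly those transforming by $|\mu^*|_k^{-h^\vee}$. This integral may be computed on the open $\sN$-orbit.
\end{proof}

\subsection{Convergence}
By (G2) the set $\Theta=\Gamma ZG(\R[[t]])$ equals $\hG_\Q G(\R[[t]])$. It is stable under left multiplication by $\hG_\Q$ and by $s^{\pm1}$. Define $\Psi$ on $\Theta$ by $\Psi(\gamma zy)=z^{h^\vee}$, for $\gamma\in\Gamma$ and $y\in G(\R[[t]])$.

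\begin{lemma}\label{conv}
The integral $\int_{\sN_s\bs\sN(R)}\Psi(s^{-1}\sn)\,d\sn$ is finite.
\end{lemma}

\begin{proof}
We use the rank one reduction of Gindikin and Karpelevich for the $\varpi$-adic valuation. For $\beta=\alpha+n\delta$ write $x_\beta(r)=x_\alpha(\varpi^nr)$. Each alcove of the standard apartment determines an Iwahori subgroup of $G(R[\varpi^{-1}])$. Let $\mathcal I$ be its preimage in $\hG$, and $b\mapsto\bar b$ the natural homomorphism $\mathcal I\to T(k)$. Every $b\in\mathcal I$ can be written as $z\varpi^\nu\gamma\varpi^{-\nu}$ with $\gamma\in\Gamma$ and $\nu$ a coweight. Put
\[
\zeta(b)=z\,|\nu^*(\bar b)|_k.
\]
By Lemma \ref{symbol} this does not depend on the expression. So $\zeta$ is a character of each $\mathcal I$. These characters agree on intersections and are trivial on root subgroups.

Take a minimal gallery $\mathcal I_0,\ldots,\mathcal I_p$, where $\mathcal I_p$ is the standard Iwahori subgroup and $\mathcal I_0=s\mathcal I_ps^{-1}$. The walls crossed are the roots $\beta_1,\ldots,\beta_p$ of the form $\alpha+n\delta$ with $\alpha>0$ and $0\le n<\alpha(\mu)$. We have $x_{\beta_j}(R)\subset\mathcal I_j$, while $x_{\beta_j}(\varpi R)$ and $x_{-\beta_j}(R)$ lie in $\mathcal I_{j-1}$. Define functions on $\Theta$ by
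\[
F_0(y)=\Psi(s^{-1}y),\qquad F_j(y)=\int_kF_{j-1}(x_{\beta_j}(r)y)\,dr.
\]
They are right invariant under $G(\R[[t]])$, and our integral is a positive multiple of $F_p(1)$. We show by induction that $F_j$ is well defined and finite, and that
\begin{equation}\label{equiv}
F_j(by)=\zeta(b)^{h^\vee}\prod_{i>j}|\bar b^{\beta_i}|_k^{-1}\cdot F_j(y),\qquad b\in\mathcal I_j .
\end{equation}
Here $\bar b^{\beta}$ is the value of the finite part of $\beta$.

For $j=0$ this follows from \eqref{dualcox}. Assume it for $j-1$, and write $\beta_j=\beta=\alpha+n\delta$. The group $\mathcal I_j$ acts on $(\mathcal I_j\cap\mathcal I_{j-1})\bs\mathcal I_j=k$ by affine maps with linear part $\bar b^{-\beta}$. A change of variables gives \eqref{equiv} for $j$.

It remains to prove finiteness. The integrand is locally constant, since $y^{-1}x_{\pm\beta}(t^mR_+)y\subset G(\R[[t]])$ for large $m$. When $|r|_k$ is large, choose $r'\in t^mR_+$ with $rr'\equiv1\bmod\varpi$. In the copy of $\mathrm{SL}_2(R)$ attached to $\beta$ we have
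\[
x_\beta(r)=b\,\dot w\,x_{-\beta}(r'),\qquad b=\begin{pmatrix}r&rr'-1\\1&r'\end{pmatrix},\qquad \dot w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Here $b\in\mathcal I_{j-1}$ and $\bar b=\alpha^\vee(r)$. Also $b\in\varpi^\nu\Gamma\varpi^{-\nu}$ for any $\nu$ with $\alpha(\nu)=n$, so $\zeta(b)=|r|_k^{2n/(\alpha,\alpha)}$. Hence the integrand equals $|r|_k^eF_{j-1}(\dot wy)$, where
\[
e=\frac{2nh^\vee}{(\alpha,\alpha)}-\sum_{i\geq j}\beta_i(\beta^\vee).
\]
If $w$ carries the standard alcove to that of $\mathcal I_{j-1}$, then $\sum_{i\geq j}\beta_i=\rho-w\rho$. Since $-\beta$ is simple for that alcove, $(w\rho)(\beta^\vee)=-1$. Also $\rho(\beta^\vee)=\rho_0(\alpha^\vee)+2nh^\vee/(\alpha,\alpha)$. Therefore $e=-\rho_0(\alpha^\vee)-1\le-2$, and the integral converges.
\end{proof}

Applying (G2) to $s^{-1}\sn s$, we may write
\[
s^{-1}\sn=\gamma\,z(\sn)\,y(\sn),\qquad \gamma\in\Gamma,\quad z(\sn)\in Z,\quad y(\sn)\in U\exp\h,
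\]
with $y(\sn)$ unique up to left multiplication by $U(\Z)$. Then
\begin{equation}\label{mass}
\T_sf(x)=\int f(y(\sn)x)\,z(\sn)^{h^\vee}d\sn,
\end{equation}
and the measure $z(\sn)^{h^\vee}d\sn$ is finite by Lemma \ref{conv}.

For a fixed $M$, the entries of $\varpi^M\Ad(y(\sn))^{\pm1}$ lie in $R\cap\R[[t]]=R_+$. So the denominators of $\Ad(y(\sn))^{\pm1}$ modulo $t^m$ are bounded, and for each $m$ the $y(\sn)$ lie in finitely many cosets $U(\Z)N_my_i$. Let $C\subset\h$ be compact, and suppose that $f\in\D$ is $N_m$-invariant over the finitely many translates of $C$ which occur. Then
\begin{equation}\label{finite}
\T_sf(x)=\sum_{i}c_if(y_ix),\qquad x\in U\times C.
\end{equation}
This is a finite sum, in which $c_i>0$ and $y_i\in U\exp\h$ depend only on $s$ and $m$, and $\Ad(y_i)$ is rational. Together with Lemma \ref{inv}, it shows that $\T_s$ preserves $\D$ and commutes with $\ZZ$.

\subsection{Adjoints}

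\begin{lemma}\label{adj}
Let $s'=\varpi^{-w_0\mu}$. There is a constant $c_s>0$ such that $\langle\T_sf,f'\rangle=c_s\langle f,\T_{s'}f'\rangle$ for all $\Gamma$-invariant critical functions $f,f'\geq0$.
\end{lemma}

\begin{proof}
Put $\Gamma_1=\Gamma$, $\Gamma_2=s\Gamma s^{-1}$ and $\Gamma'=Z\Gamma_1\cap Z\Gamma_2$. The function $F(x)=f(s^{-1}x)f'(x)$ has level $2h^\vee$, and it transforms under $\Gamma'$ by a positive character $\omega$ which does not depend on $f,f'$. Note that $s'$ is conjugate to $s^{-1}$ under $G(\Z)$. By Lemma \ref{inv}, the two inner products are therefore constant multiples of
\[
J_i(F)=\int_{\Gamma_i\bs X}\int_{\Gamma'\bs Z\Gamma_i}F(\gamma x)\,d\gamma,\qquad i=1,2.
\]
Here $\gamma$ is taken in $\Gamma_i$, and for $i=2$ both integrals are transported by $s$.

Let $\Sigma=\Gamma'\cap U=U(\Z)\cap sU(\Z)s^{-1}$. The space $\Sigma\bs U(\Z)$ is profinite, and $\Sigma\bs U$ is an inverse limit of compact nilmanifolds. By Lemma \ref{siegel} there is a positive function $\eta(H)$ with $\PP\eta$ finite everywhere. Let $\eta'$ be the sum of its translates over $Z\Sigma\bs\Gamma'$, and put $\phi=F\eta/\eta'$. Then $\phi\geq0$ is $\Sigma$-invariant and
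\[
F(x)=\sum_{\gamma'\in Z\Sigma\bs\Gamma'}\omega(\gamma')^{-1}\phi(\gamma'x).
\]

Summation over $\gamma'$ followed by integration over $\Gamma'\bs Z\Gamma$ defines a right $\Gamma$-invariant measure on $\Sigma\bs\Gamma$. This space is a countable disjoint union of translates of $\Sigma\bs U(\Z)$. The latter maps bijectively onto a compact open subset of $\Gamma'\bs Z\Gamma$, so the measure on it is a positive multiple of the invariant probability measure. Unfolding by Lemma \ref{measure}, we find that $J_1(F)$ is a positive constant times
\[
\int_{\Sigma\bs U\times\h}\phi(ua)\,a^{-2\rho}\,du\,dH,
\]
where $du$ is the unique invariant probability measure on $\Sigma\bs U$. The same holds for $J_2(F)$, because $s$ normalizes $U$, translates $H$, and multiplies $a^{2\rho}$ by a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hecke}]
Only boundedness and cuspidality remain. Choose a positive $f_0\in\D$. By (G3), the continuous $\Gamma Z$-invariant functions $\T_sf_0/f_0$ and $\T_{s'}f_0/f_0$ are bounded. By the Cauchy--Schwarz inequality,
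\[
|\T_sf|^2\le\T_sf_0\cdot\T_s(|f|^2/f_0)\ll f_0\,\T_s(|f|^2/f_0).
\]
Integrating and using Lemma \ref{adj} gives $\|\T_sf\|\ll\|f\|$.

Let $f\in\D$. In \eqref{finite}, each function $u\mapsto f(y_iux)$ on $U_j/N_m$ is periodic under a subgroup of finite index in the integral points, and its mean value is $f_{U_j}(y_ix)$. Hence $(\T_sf)_{U_j}(x)=\sum c_if_{U_j}(y_ix)$. Since $f_{U_j}$ is invariant under $U(\Z)N_2$, we may use the $c_i,y_i$ for $m=2$ in this formula. It then extends by continuity to all $f\in L^2$, so $\T_s$ preserves $L^2_\cusp$.
\end{proof}

\section{Cuspidal eigenforms}\label{s6}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $G$ be a simple simply connected Chevalley group and let $q>1$.

(i) Each of the spaces $L^2$ and $L^2_\cusp$ has an orthonormal basis of continuous functions which are joint eigenfunctions of $\ZZ$ and of all the $\T_s$, $s\in\mathcal S$.

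(ii) The space $L^2_\cusp$ is infinite dimensional, and the eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of $\Delta$ on it satisfy \eqref{growth}.

(iii) For every $s\in\mathcal S$, infinitely many members of the cuspidal basis have nonzero $\T_s$-eigenvalue.
\end{theorem}

\begin{proof}
The bounded operator $\T_s$ and its adjoint preserve the core $\D$ and commute there with $\Delta$. So they commute with every $\Pi_\lambda$. By Proposition \ref{zaction} and Theorem \ref{hecke}, $\ZZ$ and the $\T_s$ act by commuting normal operators on the finite dimensional spaces $\mathcal V_\lambda$ and $\mathcal V_\lambda\cap L^2_\cusp$. With Propositions \ref{upper} and \ref{cont}, this proves (i).

By Theorem \ref{weyl} we have $\log(\lambda_j/\log\lambda_j)=\sqrt{8\log q\log j/\dim G}+O(1)$, which gives (ii).

For (iii) use the test functions of Section \ref{s4} with $m=1$, a fixed non-nilpotent $\xi$, and a fixed nonzero $\varphi\geq0$. Put $g_j=\PP\phi_{j\xi,\varphi}$. The $g_j$ with $j\geq1$ are cuspidal, mutually orthogonal and of equal norm, so they tend weakly to zero. Moreover $g_j=g_0\theta^j$ with $g_0\geq0$ and $|\theta|=1$.

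Choose $x$ with $\T_sg_0(x)>0$. Formula \eqref{finite} holds for all $s\in\mathcal S$ by composition, and here $m$ can be taken independent of $j$. So $\T_sg_j(x)$ is a finite sum $\sum_ic_i'\theta_i^j$, with $c_i'\geq0$ not all zero and $|\theta_i|=1$. By Dirichlet's approximation theorem it does not tend to zero. If $\T_s$ had finite rank on $L^2_\cusp$, then $\T_sg_j$ would tend to zero in a finite dimensional space of continuous functions, hence pointwise. This is a contradiction.
\end{proof}

\begin{remark}\label{oper}
Let $f$ be one of these eigenforms. Since $E_nf\neq0$ for some $n$, the character by which $\ZZ$ acts on $f$ is continuous. By the theorem of Feigin and Frenkel \cite{FF}, \cite[Chapter 4]{F}, $\ZZ$ is the algebra of functions on the space of opers for the Langlands dual group on the formal punctured disc. So $f$ determines such an oper.
\end{remark}

\subsection{Explicit examples}
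Let $\psi$ be the character of $[U]$ which is $e^{2\pi i\sigma}$ on each of the $\ell+1$ simple root subgroups. For $v\in C_c^\infty(\h)$ define $\phi_v\in\D_c$ by $\phi_v^\flat(u,H)=\psi(u)v(H)$. By \eqref{lap} we have $\Delta\phi_v=\phi_{\mathcal Hv}$, where
\[
\mathcal H=-\sum_{i=1}^\ell\partial_i^2+4\pi^2\sum_{i=0}^\ell(\alpha_i,\alpha_i)\,a^{2\alpha_i}
\]
is the Hamiltonian of the quantum periodic Toda lattice.

\begin{proposition}\label{toda}
The map $v\mapsto\kappa^{-1/2}\PP\phi_v$ extends to an isometry of $L^2(\h)$ into $L^2_\cusp$ which intertwines $\mathcal H$ with $\Delta$. For $s=\varpi^\mu$, the operator $\T_s$ acts on the image by the scalar
\[
\theta_s=\int_{\{\sn\,:\,y(\sn)\in U\}}\psi(y(\sn))\,z(\sn)^{h^\vee}d\sn,
\]
which is a finite exponential sum. In particular every $L^2$-eigenfunction of $\mathcal H$ gives a nonzero cuspidal Hecke eigenform with the same eigenvalue.
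\end{proposition}

\begin{proof}
Since $\delta=\sum m_iw^{-1}\alpha_i$, some $w^{-1}\alpha_i$ has positive $\alpha_j$-coefficient. So $wU_jw^{-1}$ contains a simple root subgroup, and $\PP\phi_v$ is cuspidal by Lemma \ref{cuspidal}.

Unfold $\langle\PP\phi_v,\PP\phi_{v'}\rangle$ as a sum over $\gamma\in U(\Z)\bs\Gamma/U(\Z)$. The term of $\gamma$ vanishes unless $\psi(\gamma u\gamma^{-1})=\psi(u)$ on $U\cap\gamma^{-1}U\gamma$. For $\gamma\in B_\Q wB_\Q$ this forces each $w\alpha_i$ to be simple or negative. Comparing heights in $\delta=\sum m_iw\alpha_i$, we see that all of them are simple, so $w=1$. Then $\gamma$ may be taken in $T(\Z)$, and it fixes $\psi$ only if it is central. Hence $\langle\PP\phi_v,\PP\phi_{v'}\rangle=\kappa\int v\bar v'$. The intertwining property passes to closures, because $\mathcal H$ is essentially self-adjoint on $C_c^\infty(\h)$.

For $f\in\D$, compute the $\psi$-Fourier coefficient of $\T_sf$ along $U$ by \eqref{mass} and \eqref{finite}. An element $y=u\exp(H')$ contributes only if the conjugate of $\psi$ by $\exp(H')$ is trivial on $U(\Z)$, that is, if all the $e^{-\alpha_i(H')}$ are integers. As $\sum m_i\alpha_i(H')=0$, this forces $H'=0$. Hence $\langle\T_sf,\PP\phi_v\rangle=\theta_s\langle f,\PP\phi_v\rangle$. So the adjoint of $\T_s$ acts on the image by $\bar\theta_s$, and by normality $\T_s$ acts by $\theta_s$. The integral is a finite sum because $\psi$ is trivial on $U(\Z)N_2$.
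\end{proof}

\begin{ex}
Let $G=\mathrm{SL}_2$, and write $a^{\alpha_1}=\sqrt q\,e^{y}$ and $a^{\alpha_0}=\sqrt q\,e^{-y}$. Then
\[
\mathcal H=-2\frac{d^2}{dy^2}+16\pi^2q\cosh2y
\]
is the modified Mathieu operator. Its spectrum is discrete and simple. Since $\ZZ$ preserves the space of functions $\phi_v$, it acts by scalars on the image of each eigenfunction. Thus every square integrable modified Mathieu function $v$ gives a nonzero cusp form $\PP\phi_v$ on the loop group of $\mathrm{SL}_2$, defined by the isometry above, which is an eigenfunction of the whole center and of all the Hecke operators.
\end{ex}

\begin{thebibliography}{GMP}

\bibitem[A]{A} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem[BD]{BD} A. Beilinson, V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

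\bibitem[BK1]{BK1} A. Braverman, D. Kazhdan, \emph{Some examples of Hecke algebras for two-dimensional local fields}, Nagoya Math. J. 184 (2006).

\bibitem[BK2]{BK2} A. Braverman, D. Kazhdan, \emph{The spherical Hecke algebra for affine Kac-Moody groups I}, Ann. of Math. 174 (2011).

\bibitem[BK3]{BK3} A. Braverman, D. Kazhdan, \emph{Representations of affine Kac-Moody groups over local and global fields: a survey of some recent results}, arXiv:1205.0870.

\bibitem[BK4]{BK4} A. Braverman, D. Kazhdan, \emph{Automorphic functions on moduli spaces of bundles on curves over local fields: a survey}, arXiv:2112.08139.

\bibitem[BKP]{BKP} A. Braverman, D. Kazhdan, M. Patnaik, \emph{Iwahori-Hecke algebras for $p$-adic loop groups}, Invent. Math. 204 (2016).

\bibitem[C]{C} P. Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. 12 (1973).

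\bibitem[CZ]{CZ} Y. Chen, Y. Zhu, \emph{Theta liftings for $(\mathrm{GL}_n,\mathrm{GL}_n)$ type dual pairs of loop groups}, arXiv:2111.09195.

\bibitem[E]{E} P. Etingof, \emph{Whittaker functions on quantum groups and $q$-deformed Toda operators}, Amer. Math. Soc. Transl. Ser. 2, 194 (1999).

\bibitem[EFK]{EFK} P. Etingof, E. Frenkel, D. Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. 172 (2023).

\bibitem[FF]{FF} B. Feigin, E. Frenkel, \emph{Affine Kac-Moody algebras at the critical level and Gelfand-Dikii algebras}, Internat. J. Modern Phys. A 7, Suppl. 1A (1992).

\bibitem[F]{F} E. Frenkel, \emph{Langlands correspondence for loop groups}, Cambridge University Press, 2007.

\bibitem[G1]{G1} H. Garland, \emph{The arithmetic theory of loop groups}, Publ. Math. IH\'ES 52 (1980).

\bibitem[G2]{G2} H. Garland, \emph{Absolute convergence of Eisenstein series on loop groups}, Duke Math. J. 135 (2006).

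\bibitem[GMP]{GMP} H. Garland, S. D. Miller, M. Patnaik, \emph{Entirety of cuspidal Eisenstein series on loop groups}, Amer. J. Math. 139 (2017).

\bibitem[GZ]{GZ} H. Garland, Y. Zhu, \emph{On the Siegel-Weil theorem for loop groups II}, Amer. J. Math. 133 (2011).

\bibitem[GR]{GR} B. Gross, M. Reeder, \emph{Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. 154 (2010).

\bibitem[K]{Kac} V. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[Ko]{Ko} M. Kontsevich, \emph{Notes on motives in finite characteristic}, Progr. Math. 270, Birkh\"auser, 2009.

\bibitem[LV]{LV} E. Lindenstrauss, A. Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. 17 (2007).

\bibitem[Li]{Li} D. Liu, \emph{Eisenstein series on loop groups}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[LZ]{LZ} D. Liu, Y. Zhu, \emph{Theta lifting for loop groups}, arXiv:1808.05005.

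\bibitem[MP]{MP} A. Moy, G. Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994).

\bibitem[Mu]{Mu} W. M\"uller, \emph{Weyl's law for the cuspidal spectrum of $\mathrm{SL}_n$}, Ann. of Math. 165 (2007).

\bibitem[S]{S} R. Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.

\end{thebibliography}

\end{document}
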